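\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{algorithm}{Algorithm}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\K}{\mathrm{K}}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\clos}{\mathrm{clos}}
\newcommand{\Crit}{\mathrm{Crit}}
\newcommand{\Irr}{\mathrm{Irr}}

\begin{document}

\title[An effective basic lemma]
{An effective basic lemma, and semi-algebraic bases of all homology groups of complex varieties}
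\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X\subset\C^k$ be an affine variety of dimension $n$, with arbitrary singularities, defined by $s$ polynomials of degree at most $d$. The basic lemma of Beilinson and Nori provides subvarieties $Z^{(0)}\subset\cdots\subset Z^{(n)}=X$ with $\dim_\C Z^{(i)}\le i$ and $\HH_q(X,Z^{(i)})=0$ for $q\le i$. We prove that all of them can be defined by equations of degree $d^{O(k)}$, and we compute them with complexity $(sd)^{k^{O(1)}}$.

Within the same complexity we compute nested compact semi-algebraic sets $Y^{(i)}\subset Z^{(i)}$ of \emph{real} dimension at most $i$ having the same vanishing property. From these we obtain semi-algebraic cycles forming a basis of each integral homology group of $X$. The exponents do not depend on $i$. This answers questions of Basu and Percival in the case of complex varieties, in all degrees at once.
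\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Throughout, $\K$ is a subfield of $\R$, and input polynomials have coefficients in $\K(\sqrt{-1})$. A \emph{variety} is a Zariski closed subset of $\C^k$. It may be singular, reducible and of mixed dimension. We regard it also as a semi-algebraic subset of $\R^{2k}$. Homology is singular homology with integer coefficients.

The Betti numbers of a variety are bounded singly exponentially in $k$. This paper is about geometric witnesses for that bound. We look for low-dimensional subsets that carry the homology, and for cycles that generate it, whose descriptions are also of singly exponential size.

\subsection{Background and history}

For a semi-algebraic set defined by $s$ polynomials of degree at most $d$ in $k$ variables, the connected components can be described with singly exponential complexity \cite{BPR}. The first $\ell$ Betti numbers, and the maps induced on the first $\ell$ homology groups, can be computed with complexity $(sd)^{k^{O(\ell)}}$ \cite{Basu,BK1,BK2}. The numerical algorithm of \cite{BCL} treats all degrees, at a cost depending on a condition number.

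Basu and Percival \cite{BP} asked for more, namely for semi-algebraic cycles that form a basis. They computed such a basis of $\HH_1$ with singly exponential complexity, and posed the problem for the higher groups. They also conjectured that a closed semi-algebraic set $X$ of complexity $C$ has nested closed ``skeleta'' $Y^{(i)}$, of dimension at most $i$ and complexity $C^{O(k^{i+1})}$, with $\HH_q(X,Y^{(i)})=0$ for $q\le i$.

The model for their conjecture is the \emph{basic lemma} of Beilinson and Nori \cite{Bei,Nori}. It says that if $W\subset X$ are affine varieties with $\dim W<n=\dim X$, then there is a subvariety $Z$ with $W\subset Z\subset X$, $\dim Z<n$, and $\HH_q(X,Z)=0$ for $q\ne n$. Repeated application gives a filtration of $X$ by subvarieties which behaves like the skeletal filtration of a cell complex. Nori's theory of motives is built on these filtrations \cite{HMS}. Basu and Percival point out that Nori's proof comes with no bound, and expect it to lead to doubly exponential complexity \cite[\S2.2]{BP}. We know of no singly exponential bound in the literature.

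More is known for smooth varieties. Scheiblechner computed the Betti numbers of smooth projective varieties in singly exponential time \cite{Sch1}. He also bounded the degrees of the forms generating the de Rham cohomology of a smooth affine variety \cite{Sch2}. Lairez, Pichon-Pharabod and Vanhove \cite{LPV} use Lefschetz pencils to obtain homology bases of smooth projective hypersurfaces, in order to compute periods.

\subsection{Model of computation and definition of complexity}

We follow \cite{BPR,BP}.

\begin{definition}[Complexity]
The complexity of an algorithm is the number of arithmetic operations and comparisons in $\K$ that it performs. Computations with integer matrices are counted in bit operations. A semi-algebraic set has complexity at most $C$ if it has a quantifier-free description in which the number of polynomials times their largest degree is at most $C$. A \emph{closed formula} is a disjunction of conjunctions of non-strict inequalities. We always assume $C,d\ge2$.
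\end{definition}

\begin{definition}[Semi-algebraic cycles]
Let $Y\subset X$ be a compact semi-algebraic set of dimension at most $i$. Let $S\subset Y$ be a closed semi-algebraic subset of dimension less than $i$, such that $Y\setminus S$ is an oriented $i$-manifold. The connected components of $Y\setminus S$, which we call \emph{sheets}, form a basis of $\HH_i(Y,S)$. A \emph{semi-algebraic $i$-cycle} is an integer combination of sheets which lies in the subgroup $\HH_i(Y)$. It determines a class in $\HH_i(X)$.
\end{definition}

\subsection{Singly vs doubly exponential}\label{subsec:single}

Triangulations and Nori's proof both remove one variable at a time, and at each stage take a discriminant of the polynomial obtained at the previous stage. Each stage may square the degree. Even a singly exponential bound for one application of the basic lemma would not help, since the lemma must then be applied to its own output, $n$ times in all. So a singly exponential bound requires a construction in which all the skeleta are obtained from the original equations in a bounded number of rounds of elimination. Ours takes two rounds.

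\section{New Results}

\subsection{An effective basic lemma}

The first theorem produces one filtration of $\C^k$ that is cellular on several varieties at once, as a triangulation would be.

\begin{theorem}\label{thm:basic}
There is an algorithm that takes as input varieties $X_1,\dots,X_m\subsetneq\C^k$, each defined by at most $s$ polynomials of degree at most $d$, and outputs varieties
\[
\cZ^{(0)}\subset\cZ^{(1)}\subset\cdots\subset\cZ^{(k)}=\C^k,\qquad \dim_\C\cZ^{(i)}\le i,
\]
with the following properties. Let $X$ be any of the $X_\nu$, and put $Z^{(i)}=X\cap\cZ^{(i)}$ and $Z^{(-1)}=\emptyset$. Then
\begin{enumerate}[(a)]
\item $Z^{(i)}=X$ for $i\ge\dim_\C X$;
\item $\HH_q(X,Z^{(i)})=0$ for $q\le i$;
\item $\HH_q(Z^{(i)},Z^{(i-1)})$ is zero for $q\ne i$, and free for $q=i$.
\end{enumerate}
Each $\cZ^{(i)}$ is a union of at most $k+1$ varieties, each defined by $k-i$ equations of degree at most $m\,d^{O(k)}$. The complexity of the algorithm is bounded by $(msd)^{k^{O(1)}}$.
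\end{theorem}

The basic lemma is the case $X_1=X$, $X_2=W$, $Z=Z^{(n-1)}$. Indeed, (a) applied to $W$ gives $W\subset Z$. If the input is defined over a subfield of $\C$, then the $\cZ^{(i)}$ can be defined over the same subfield, since the radii $r_j$ in the construction may be taken to be integers.

\subsection{Semi-algebraic skeleta and homology bases}

\begin{theorem}\label{thm:skeleta}
With the notation and within the complexity bound of Theorem~\ref{thm:basic}, one can compute closed formulas for compact semi-algebraic sets
\[
Y^{(0)}\subset Y^{(1)}\subset\cdots\subset Y^{(k)},\qquad Y^{(i)}\subset Z^{(i)},\qquad \dim_\R Y^{(i)}\le i,
\]
such that each inclusion $Y^{(i)}\hookrightarrow Z^{(i)}$ induces an isomorphism in homology. In particular,
\[
\HH_q(X,Y^{(i)})=0\quad\text{for } q\le i,
\]
and $\HH_*(X,Y^{(n)})=0$ for $n=\dim_\C X$.
\end{theorem}

\begin{theorem}\label{thm:basis}
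There is an algorithm that takes as input a variety $X\subsetneq\C^k$ defined by $s$ polynomials of degree at most $d$, and outputs, for every $i$, semi-algebraic $i$-cycles $\gamma_{i,1},\dots,\gamma_{i,b_i}$ in $X$ and the orders of their classes, such that
\[
\HH_i(X)=\langle[\gamma_{i,1}]\rangle\oplus\cdots\oplus\langle[\gamma_{i,b_i}]\rangle .
\]
The complexity of the algorithm, the number and complexity of the sheets, and the bit-sizes of their coefficients are all bounded by $(sd)^{k^{O(1)}}$.
\end{theorem}

The proof computes a complex of free groups of semi-algebraic chains, so it gives bases with coefficients in any field as well.

\begin{remark}
For complex varieties, Theorem~\ref{thm:skeleta} replaces the exponent $O(k^{i+1})$ conjectured in \cite{BP} by a polynomial in $k$ independent of $i$. This is stronger once $i$ exceeds an absolute constant. We have not tried to match the conjectured exponents for the first few $i$. We do \emph{not} prove Theorems~\ref{thm:skeleta} and~\ref{thm:basis} for arbitrary semi-algebraic sets (see Section~\ref{sec:conclusion}).
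\end{remark}

\begin{remark}[Quasi-projective varieties]
Let $X\subset\mathbb{P}^k$ be the set where all the forms $P_a$ vanish and not all the forms $Q_b$ do, all of positive degree. Following Jouanolou \cite{Jou}, let $\widetilde X$ be the affine variety of pairs $(M,y)$, where $M$ is a square matrix with columns $M_0,\dots,M_k$, and
\[
M^2=M,\qquad \operatorname{tr}M=1,\qquad P_a(M_l)=0,\qquad \textstyle\sum_{b,l}y_{bl}Q_b(M_l)=1 .
\]
The $Q_b$ can first be replaced by $k+2$ polynomials with the same zeros in $\C^{k+1}$ (see Algorithm~\ref{alg:residual}), so there are $O(k^2)$ variables. The map $(M,y)\mapsto\operatorname{im}M$ is a composition of two bundles with affine spaces as fibres, hence a homotopy equivalence $\widetilde X\to X$. It sends the cycles of Theorem~\ref{thm:basis} to a basis of $\HH_*(X)$.
\end{remark}

\subsection{Comparison with earlier constructions}

An affine variety of dimension $n$ has the homotopy type of an $n$-dimensional complex, by theorems of Andreotti--Frankel \cite{AF}, Karchyauskas \cite{Kar} and Hamm \cite{Hamm}. The set $Y^{(n)}$ is an effective form of this fact at the level of homology.

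Several of our ingredients are classical. Joining a base point to the critical values of a projection goes back to Lefschetz. Doing so one coordinate after another, along polar varieties \cite{LT}, underlies L\^e's vanishing polyhedra \cite{LM}. Projections that make a discriminant monic are used in \cite{Nori}. Residual intersections are the basis of the St\"uckrad--Vogel cycle \cite{Vogel}. Covering a complement by Stein sets is a standard way to prove Lefschetz theorems. Our contribution is to combine these so that no skeleton is constructed from another skeleton, and no discriminant from another discriminant. We also use no Whitney stratification, and no hyperplane that is merely known to be generic.

Section~\ref{sec:prelim} collects the tools, and Section~\ref{sec:proofs} contains the proofs.

\section{Preliminaries}\label{sec:prelim}

\subsection{Some notation}

We write $V(\cdot)$ for zero sets in $\C^k$ and $\clos$ for Euclidean closure. We put $\pi_j(z)=z_{\le j}=(z_1,\dots,z_j)$, and use $z_{<j}$ similarly.

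A polynomial in $z_{\le j}$ is \emph{$j$-monic} if its leading coefficient in $z_j$ is a non-zero constant. A non-zero polynomial in $z_{\le j}$ of degree $\delta$ becomes $j$-monic after a substitution $z_l\mapsto z_l+c_lz_j$ $(l<j)$, with suitable $c_l\in\{0,\dots,\delta\}$ found by search. We call this a \emph{shear at level $j$}. It does not change the fibres of $\pi_l$ for $l\ge j$. It also keeps $l$-monic polynomials $l$-monic for $l>j$.

\subsection{Algorithms for semi-algebraic sets}\label{subsec:tools}

For sets of complexity $C$ in $\R^N$, the following tasks have complexity $C^{N^{O(1)}}$ \cite[Chapters 13, 14, 16]{BPR}:
\begin{enumerate}[(i)]
\item eliminating a bounded number of blocks of $O(N)$ quantifiers;
\item listing the realizable sign conditions, with a point in each of their connected components;
\item computing the dimension;
\item describing the connected components by quantifier-free formulas.
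\end{enumerate}
The same bound holds for a bounded number of these operations in succession. If a set has empty interior, the product of the non-zero polynomials in its description vanishes on it.

The next lemma is a form of Solern\'o's effective finiteness theorem \cite{Sol}.

\begin{lemma}\label{lem:closed}
A closed formula for a compact set $Y\subset\R^N$ of complexity $C$ can be computed with complexity $C^{N^{O(1)}}$.
\end{lemma}

\begin{proof}
Consider a realizable sign condition, on the polynomials describing $Y$, whose realization misses $Y$. Write it as $f=0,\ g_1>0,\dots,g_p>0$, with $f$ a sum of squares, and put $g=\prod g_l$. On the compact set $Y'=Y\cap\{g_1\ge0,\dots,g_p\ge0\}$, the function $g$ vanishes wherever $f$ does. By (i), the image of $Y'$ under $(g,f)$ is described by polynomials of degree at most $M=C^{N^{O(1)}}$. The leading Puiseux exponents of their branches are at most $M$. Hence $g^M\le cf$ on $Y'$ for some $c$, and we find such a $c\in\K$ by (i) and a root bound.

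The clause $(g^M\le cf)\vee\bigvee_l(g_l\le0)$ holds on $Y$ and fails on the sign condition. So the conjunction of all these clauses defines $Y$. To get a closed formula, list the realizable sign conditions on the new polynomials that satisfy this conjunction, and relax their strict inequalities.
\end{proof}

\subsection{An elimination lemma}

\begin{lemma}\label{lem:elim}
Let $f,g_1,\dots,g_c$ be polynomials of degree at most $\delta$, where $c\le k$ and $\delta\ge3$, and let $\Gamma=V(g_1,\dots,g_c)\setminus V(f)$. Suppose that the image of $\Gamma$ under $(\pi_j,f)$ is not Zariski dense in $\C^{j+1}$. Then one can compute, with complexity $\delta^{O(k^2)}$, a non-zero polynomial $u(z_{\le j})$ of degree $\delta^{O(k)}$ that vanishes on $\clos(\Gamma)\cap V(f)$.
\end{lemma}

\begin{proof}
Let $T$ be a new variable and $g_0=T-f$. The projection of the zero set of $g_0,\dots,g_c$ to the coordinates $(z_{\le j},T)$ is not dense. By the B\'ezout inequality \cite{Heintz}, a non-zero polynomial $\Psi(z_{\le j},T)$ of degree at most $\delta^{k+1}$ vanishes on it. By the effective Nullstellensatz \cite{Kollar}, some power of $\Psi$ equals $\sum A_ag_a$ with $\deg A_ag_a\le(1+\deg\Psi)\delta^{k+1}$.

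So linear algebra in degree $\delta^{O(k)}$ finds a non-zero $\Phi(z_{\le j},T)$ in the ideal $(g_0,\dots,g_c)$. Write $\Phi=T^p\Phi_1$ with $T\nmid\Phi_1$, and put $u=\Phi_1(z_{\le j},0)$. The function $\Phi_1(z_{\le j},f(z))$ vanishes on $\Gamma$, hence on its closure. On $V(f)$ it equals $u$.
\end{proof}

\subsection{Cohomology with compact supports}

Cohomology is taken with coefficients in an arbitrary field $\Lambda$. Semi-algebraic pairs have finitely generated homology. So if their cohomology vanishes in degrees $\le i$ for every $\Lambda$, then so does their integral homology.

For a locally closed set $A$, let $\Lambda_A$ be the constant sheaf on $A$ extended by zero. We call a bounded complex of sheaves \emph{locally constant} if its cohomology sheaves are. If two terms of an exact triangle are locally constant, so is the third. We use the following standard facts \cite[Chapter II]{KS}.

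\begin{enumerate}
\item[(C1)] For a compact pair, $\HH^q(A,A')=\HH^q_c(A\setminus A')$.
\item[(C2)] The stalks of $Rp_!\cF$ are the compactly supported cohomology groups of the fibres of $p$. So $\HH_c^*$ of the total space vanishes if it vanishes on every fibre.
\item[(C3)] A locally constant complex on a half-open interval has $\HH_c^*=0$.
\item[(C4)] Let $U=\bigcup U_e$ be a finite union of open sets, and put $U_I=\bigcap_{e\in I}U_e$. There is an exact sequence
\[
\cdots\to\bigoplus_{|I|=2}\Lambda_{U_I}\to\bigoplus_{|I|=1}\Lambda_{U_I}\to\Lambda_U\to0 .
\]
Hence $\HH^q_c(U)=0$ provided that $\HH_c^{q+|I|-1}(U_I)=0$ for all $I\neq\emptyset$.
\end{enumerate}

\begin{lemma}\label{lem:stein}
Let $\Omega$ be the complement of the zero set of a polynomial in an open polydisc of dimension $N$. Let $A\subset\Omega$ be the common zero set of $c$ polynomials. Then $\HH^q_c(A)=0$ for $q<N-c$.
\end{lemma}

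\begin{proof}
A Stein manifold of dimension $N$ has no homology above degree $N$ \cite{AF}. By Poincar\'e duality it has $\HH^q_c=0$ for $q<N$. This applies to $\Omega$, which settles the case $c=0$. It also applies to all intersections of the $c$ principal open sets that cover $\Omega\setminus A$. By (C4), $\HH^q_c(\Omega\setminus A)=0$ for $q\le N-c$. Now use the exact sequence $\HH^q_c(\Omega)\to\HH^q_c(A)\to\HH_c^{q+1}(\Omega\setminus A)$.
\end{proof}

\section{Proofs of Theorems~\ref{thm:basic}, \ref{thm:skeleta} and \ref{thm:basis}}\label{sec:proofs}

\subsection{Outline of the proofs}

\begin{enumerate}[Step 1.]
\item We compute polynomials $h_1,\dots,h_k$ such that, away from $V(h_e)$, the variety $X$ is locally defined by $k-e$ equations. This is the first round of elimination.
\item We compute coordinates and polynomials $\Delta_j(z_{\le j})$, outside whose zeros the cohomology of the fibres of $\pi_j$ is locally constant. This is the second round. Joining the roots of each $\Delta_j$ to a base point by segments gives a compact set $B$ that carries the homology of all the varieties involved.
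\item We define $\cZ^{(i)}$ by a formula in the $h_e$ and coordinate hyperplanes, and put $Y^{(i)}=Z^{(i)}\cap B$. The vanishing is proved by covering the complement of $Z^{(i)}$ by open sets to which Lemma~\ref{lem:stein} applies. The singularities of $Z^{(i)}$ are never examined, and this is what avoids the iteration described in Section~\ref{subsec:single}.
\item The groups $\HH_i(Y^{(i)},Y^{(i-1)})$ are homology groups in top degree. We compute them, with their boundary maps, from curves.
\end{enumerate}

\subsection{Implementing Step 1: residual hypersurfaces}

\begin{algorithm}[Residual hypersurfaces]\label{alg:residual}\leavevmode

\noindent\textbf{Input:} $X_1,\dots,X_m$ as in Theorem~\ref{thm:basic}.

\noindent\textbf{Output:} Non-zero polynomials $h_1,\dots,h_k$, and for each $X=X_\nu$ non-zero polynomials $F_1,\dots,F_{k+1}$ with $X=V(F_1,\dots,F_{k+1})$.

\noindent\textbf{Procedure:}
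\begin{enumerate}[1.]
\item For each $X=V(P_1,\dots,P_s)$, and for $c=1,\dots,k+1$, find $t\in\{1,\dots,s(d^k+1)\}$ such that $F_c=\sum_pt^{p-1}P_p$ is non-zero and
\begin{equation}\label{eq:residual}
\dim_\C\bigl(V(F_1,\dots,F_c)\setminus X\bigr)\le k-c .
\end{equation}
\item For $e=k,\dots,1$ do the following. For each $X$, apply Lemma~\ref{lem:elim} with $j=e$ and $f=F_{k-e+1}$ to
\[
\Gamma_e=V(F_1,\dots,F_{k-e})\setminus V(F_{k-e+1}).
\]
Let $h_e$ be the product of the $m$ resulting polynomials. Make $h_e$ $e$-monic by a shear at level $e$.
\end{enumerate}

\noindent\textbf{Complexity:} $(msd)^{k^{O(1)}}$. Moreover, $\deg h_e\le m\,d^{O(k)}$.
\end{algorithm}

For $0\le b\le k$ we put $V_b=V(h_{b+1},\dots,h_k)$, so that $V_0\subset\cdots\subset V_k=\C^k$.

\begin{proposition}\label{prop:residual}
Algorithm~\ref{alg:residual} is correct. For each $X=X_\nu$ its output satisfies:
\begin{enumerate}[(a)]
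\item $\dim_\C V_b\le b$;
\item $X\setminus V(h_e)$ is open and closed in $V(F_1,\dots,F_{k-e})\setminus V(h_e)$;
\item $X\subset V_b$ if $b\ge\dim_\C X$.
\end{enumerate}
\end{proposition}

\begin{proof}
The variety $V(F_1,\dots,F_{c-1})$ has at most $d^k$ irreducible components. A component not contained in $X$ lies in $V(F_c)$ for fewer than $s$ values of $t$. Likewise $F_c=0$ for fewer than $s$ values. So a suitable $t$ exists, and a dimension computation recognizes it. For $c=k+1$, \eqref{eq:residual} says that $X=V(F_1,\dots,F_{k+1})$. Lemma~\ref{lem:elim} applies because $\dim\Gamma_e\le e$. It is only applied to polynomials of degree at most $d$, which gives the stated bounds.

Part (a) holds because each $h_e$ is $e$-monic. Every component of $V(F_1,\dots,F_{k-e})$ has dimension at least $e$. By \eqref{eq:residual}, a component not contained in $X$ is not contained in $V(F_{k-e+1})$. So $\clos(\Gamma_e)$ is the union of these components, and
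\[
V(F_1,\dots,F_{k-e})=X\cup\clos(\Gamma_e).
\]
Since $h_e$ vanishes on $X\cap\clos(\Gamma_e)$, we get (b). If $e>\dim X$, then no component is contained in $X$. Hence $X\subset\clos(\Gamma_e)$ and $h_e$ vanishes on $X$, which is (c).
\end{proof}

These three properties do not depend on the coordinates, which will change again in the next step.

\subsection{Implementing Step 2: towers and their spines}

\subsubsection{Towers}

For a non-zero polynomial $f$ and $1\le j\le k$, put
\[
\Crit_j(f)=\{z\mid f(z)\ne0,\ \partial f/\partial z_l\,(z)=0\text{ for all }l>j\},
\qquad
\Sigma_j(f)=\clos(\Crit_j(f))\cap V(f).
\]
In particular, $\Sigma_k(f)=V(f)$.

\begin{definition}
A \emph{tower} is a tuple $(\Delta_1,\dots,\Delta_k)$, where $\Delta_j(z_{\le j})$ is non-constant and $j$-monic. A non-zero polynomial $f$ is \emph{adapted} to the tower if $\Delta_j$ vanishes on $\Sigma_j(f)$ for every $j$. A variety is adapted if it can be written as $V(g_1,\dots,g_p)$, $p\ge0$, where the product of every non-empty subfamily of the $g_a$ is adapted.

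Given radii $r_1,\dots,r_k>0$, let $\DD_j=\{|z_j|\le r_j\}$ and $\DD=\DD_1\times\cdots\times\DD_k$. Partial products are written $\DD_{<j}$, $\DD_{\le j}$, and so on. We call $\DD$ \emph{admissible} if, for every $j$ and every $x\in\DD_{<j}$, all roots of $\Delta_j(x,\cdot)$ lie in the interior of $\DD_j$.
\end{definition}

Since $\Delta_j$ is $j$-monic, the $j$-th condition holds once $r_j$ is large in terms of $r_1,\dots,r_{j-1}$. Notice that the $\Delta_j$ themselves are not required to be adapted.

\begin{algorithm}[Adapted tower]\label{alg:tower}\leavevmode

\noindent\textbf{Input:} A finite family $\mathcal G$ of non-zero polynomials of degree at most $\delta$, where $\delta\ge3$.

\noindent\textbf{Output:} Linear coordinates, a tower to which every $f\in\mathcal G$ is adapted, and admissible radii in $\K$.

\noindent\textbf{Procedure:}
\begin{enumerate}[1.]
\item For $j=k,\dots,1$, apply Lemma~\ref{lem:elim} to $\Gamma=\Crit_j(f)$ for each $f\in\mathcal G$. Let $\Delta_j$ be $z_j$ times the product of the results. Make it $j$-monic by a shear at level $j$.
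\item For $j=1,\dots,k$, bound the coefficients of $\Delta_j(x,\cdot)$ on $\DD_{<j}$ by the triangle inequality. Take $r_j$ larger than the resulting Cauchy bound for the roots.
\end{enumerate}

\noindent\textbf{Complexity:} $(|\mathcal G|\,\delta)^{k^{O(1)}}$. Moreover, $\deg\Delta_j\le|\mathcal G|\,\delta^{O(k)}$.
\end{algorithm}

\begin{proof}[Proof of correctness and complexity of Algorithm~\ref{alg:tower}]
The differential of $(\pi_j,f):\C^k\to\C^{j+1}$ is not surjective at any point of $\Crit_j(f)$. By Sard's theorem, the constructible image of $\Crit_j(f)$ is not dense, so Lemma~\ref{lem:elim} applies. The set $\Sigma_l(f)$ depends only on $f$ and on the fibres of $\pi_l$. Hence a shear at level $j$ preserves what was achieved at the levels $l\ge j$. The lemma is applied only to members of $\mathcal G$ and their first derivatives, which gives the bounds.
\end{proof}

\subsubsection{Local constancy}

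Fix a tower and an admissible polydisc $\DD$. For a locally closed set $A\subset\C^k$, define a complex on $\DD_{\le j}$ by
\[
\cF_j(A)=R\pi_{j!}\,\Lambda_{A\cap\DD}.
\]

\begin{proposition}\label{prop:constant}
If $A$ is an adapted variety, then $\cF_j(A)$ is locally constant on $\DD_{\le j}\cap\{\Delta_j\ne0\}$.
\end{proposition}

\begin{proof}
The statement is clear for $A=\C^k$. Let $A=V(g_1,\dots,g_p)$, and apply the exact sequence in (C4) to the sets $\{g_a\neq0\}$. It shows that $\Lambda_A$ is built by exact triangles from $\Lambda_{\C^k}$ and the sheaves $\Lambda_{V(f)}$, where $f$ runs over products of the $g_a$. So we may assume that $A=V(f)$ with $f$ adapted. The case $j=k$ is then trivial, since $\Delta_k$ vanishes on $A$.

Let $j<k$, and let $N\subset\DD_{\le j}\cap\{\Delta_j\ne0\}$ be compact and convex. The polydisc $\DD_{>j}$ is a manifold with corners. Its open faces are indexed by the sets $J\subset\{j+1,\dots,k\}$ of indices $l$ with $|z_l|=r_l$. We claim that there is an $\varepsilon_0>0$ such that, for every $x\in N$, the function $|f(x,\cdot)|^2$ has no critical point with $0<|f|\le\varepsilon_0$ on any face.

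Suppose not. Then there is a sequence of such critical points, on a single face $J$, converging to a point $z\in N\times\DD_{>j}$ with $f(z)=0$. Let $l=\max(J\cup\{j\})$. For $p>l$, the coordinate $z_p$ varies in an open disc on this face, and $\partial|f|^2/\partial z_p=\bar f\,\partial f/\partial z_p$. So the sequence lies in $\Crit_l(f)$. Thus $z\in\Sigma_l(f)$ and $\Delta_l(z_{\le l})=0$. If $l=j$, this contradicts the choice of $N$. If $l>j$, then $|z_l|=r_l$, which contradicts admissibility. The claim follows.

Fix $0<\varepsilon\le\varepsilon_0$. By compactness, $\varepsilon^2$ remains a regular value on every face for all $x$ in an open neighbourhood of $N$ in $\C^j$. By Ehresmann's theorem for manifolds with corners, the set
\[
A_\varepsilon=\{z\in N\times\DD_{>j}\mid |f(z)|\le\varepsilon\}
\]
is a fibre bundle over $N$. As $N$ is contractible, restriction from $A_\varepsilon$ to any fibre is an isomorphism in cohomology. The sheaf cohomology of a decreasing intersection of compact sets is the direct limit of their cohomology. Letting $\varepsilon\to0$, we find that
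\[
\HH^*\bigl(A\cap(N\times\DD_{>j})\bigr)\longrightarrow\HH^*\bigl(A\cap(\{x\}\times\DD_{>j})\bigr)
\]
is an isomorphism for every $x\in N$. By (C2), the cohomology sheaves of $\cF_j(A)$ are constant on $N$.
\end{proof}

\begin{lemma}\label{lem:dim}
If $A$ is adapted and $\dim_\C A<j$, then $\Delta_j$ vanishes on $A$.
\end{lemma}

\begin{proof}
The zero-th cohomology sheaf of $\cF_j(A)$ has non-zero stalks exactly on $\pi_j(A\cap\DD)$, a set with empty interior in $\DD_{\le j}$. By Proposition~\ref{prop:constant}, this set lies in $\{\Delta_j=0\}$. This holds for every admissible polydisc, and these cover $\C^k$.
\end{proof}

\subsubsection{The spine}

For $x\in\DD_{<j}$, let $T_j(x)\subset\DD_j$ be the union of the straight segments from the boundary point $r_j$ to the roots of $\Delta_j(x,\cdot)$. Put
\begin{equation}\label{eq:spine}
B_j=\{z_{\le j}\mid z_l\in T_l(z_{<l})\text{ for all }l\le j\},\qquad B=B_k .
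\end{equation}
Each $B_j$ is compact, being a projection of the compact set of all $(z,\rho,\tau)$ with
\[
\Delta_l(z_{<l},\rho_l)=0,\qquad 0\le\tau_l\le1,\qquad z_l=r_l+\tau_l(\rho_l-r_l)\qquad(l\le j).
\]
For $0\le a\le k$, let
\[
L_a=\{z\in\C^k\mid z_1=r_1,\dots,z_a=r_a\}.
\]

\begin{proposition}\label{prop:spine}
If $A$ is adapted and $0\le a\le k$, then both inclusions
\[
A\cap L_a\cap B\ \subset\ A\cap L_a\cap\DD\ \subset\ A\cap L_a
\]
induce isomorphisms in homology.
\end{proposition}

\begin{proof}
We first shrink one coordinate. Let $N\subset\DD_{<j}$ and $C\subset N\times\DD_j$ be compact semi-algebraic sets. Suppose that each fibre $C_x$ is either $T_j(x)$, or a closed disc centred at $0$ containing the roots of $\Delta_j(x,\cdot)$. We claim that
\begin{equation}\label{eq:shrink}
A\cap(C\times\DD_{>j})\ \subset\ A\cap(N\times\DD_j\times\DD_{>j})
\end{equation}
induces an isomorphism in homology.

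By (C1) and (C2), it suffices to show that $\HH_c^*(\DD_j\setminus C_x,\cF_j(A))=0$ for each $x\in N$. On this set $\cF_j(A)$ is locally constant, by Proposition~\ref{prop:constant}. Send $\zeta\in\DD_j\setminus C_x$ to the direction of $\zeta-r_j$ in the first case, and to the direction of $\zeta$ in the second. All non-empty fibres of this map are half-open intervals. So the claim follows from (C2) and (C3).

Apply \eqref{eq:shrink} for $j=a+1,\dots,k$, with $N=B_{j-1}\cap\pi_{j-1}(L_a)$ and $C=B_j\cap\pi_j(L_a)$. Since $(r_1,\dots,r_a)\in B_a$, this leads from $A\cap L_a\cap\DD$ to $A\cap L_a\cap B$.

Next let $\DD'\supset\DD$ be an admissible polydisc with the same first $a$ radii. Apply \eqref{eq:shrink} to $\DD'$, for $j=a+1,\dots,k$, with $N=\DD_{<j}\cap\pi_{j-1}(L_a)$ and $C=N\times\DD_j$. We find that $A\cap L_a\cap\DD\subset A\cap L_a\cap\DD'$ induces an isomorphism in homology. Every compact subset of $L_a$ lies in some such $\DD'$, so we conclude by passing to the direct limit.
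\end{proof}

\subsection{Implementing Step 3: proofs of Theorems~\ref{thm:basic} and \ref{thm:skeleta}}

\begin{algorithm}[Skeleta]\label{alg:skeleta}\leavevmode

\noindent\textbf{Input:} $X_1,\dots,X_m$ as in Theorem~\ref{thm:basic}.

\noindent\textbf{Output:} The varieties $\cZ^{(i)}$, and for each $X=X_\nu$ the sets $Y^{(i)}$.

\noindent\textbf{Procedure:}
\begin{enumerate}[1.]
\item Run Algorithm~\ref{alg:residual}.
\item Run Algorithm~\ref{alg:tower} on the products of all non-empty subfamilies of $(F_1,\dots,F_{k+1},h_1,\dots,h_k)$, taken for all the $X_\nu$.
\item In the resulting coordinates, output
\begin{equation}\label{eq:Z}
\cZ^{(i)}=\bigcup_{a=0}^{k-i}L_a\cap V_{a+i}\qquad(0\le i\le k).
\end{equation}
\item Using quantifier elimination and Lemma~\ref{lem:closed}, output closed formulas for $Y^{(i)}=X\cap\cZ^{(i)}\cap B$.
\end{enumerate}

\noindent\textbf{Complexity:} $(msd)^{k^{O(1)}}$.
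\end{algorithm}

\begin{proof}[Complexity analysis of Algorithm~\ref{alg:skeleta}]
The family in Line 2 has at most $m2^{2k+1}$ members, of degree $m\,d^{O(k)}$. So $\deg\Delta_j\le(md)^{O(k^2)}$. The set $B$ is defined by one block of $3k$ real existential quantifiers. The bound now follows from Section~\ref{subsec:tools} and the bounds for Algorithms~\ref{alg:residual} and~\ref{alg:tower}.
\end{proof}

Fix $X=X_\nu$, and write $h_I=\prod_{e\in I}h_e$. By Line 2, the varieties $X$, $V_b$, $X\cap V_b$ and $X\cap V(h_I)$ are adapted. The next proposition is the key vanishing statement.

\begin{proposition}\label{prop:vanish}
Let $0\le a<k$, let $I\subset\{a+1,\dots,k\}$ be non-empty, and let $e=\max I$. Put
\[
U_I=\{z\in X\cap\DD\cap(L_a\setminus L_{a+1})\mid h_I(z)\ne0\}.
\]
Then $\HH^q_c(U_I)=0$ for $q<e-a$.
\end{proposition}

\begin{proof}
Write $t=z_{a+1}$ and $\DD^*=\DD_{a+1}\setminus\{r_{a+1}\}$, and put $G=X\setminus V(h_I)$. Apply Proposition~\ref{prop:constant} to $X$ and to $X\cap V(h_I)$. It shows that $\cF_l(G)$ is locally constant where $\Delta_l\ne0$, and in particular where $|z_l|=r_l$.

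We first show that the boundaries of the discs $\DD_l$, $l>a+1$, contribute nothing. For $a+1\le l\le k$, put
\[
G_l=\{z\in G\cap\DD\cap L_a\mid |z_p|<r_p\text{ for }a+2\le p\le l\},\qquad \cE_l=Rt_!\,\Lambda_{G_l}.
\]
Each $\cE_l$ is a complex on $\DD_{a+1}$. We have $\HH^*_c(U_I)=\HH_c^*(\DD^*,\cE_{a+1})$, and $\cE_{a+1}$ is locally constant on the circle $\partial\DD_{a+1}$.

For $l\ge a+2$, the set $G_{l-1}\setminus G_l$ is the part of $G\cap\DD$ that $\pi_l$ maps into
\[
\{(r_1,\dots,r_a)\}\times\DD_{a+1}\times Q,\qquad
Q=\operatorname{int}\DD_{a+2}\times\cdots\times\operatorname{int}\DD_{l-1}\times\partial\DD_l .
\]
The complex $\cF_l(G)$ is locally constant there. Each of its cohomology sheaves is therefore pulled back from $Q$, and so has constant higher direct images under $t_!$. Thus the cone of $\cE_l\to\cE_{l-1}$ is locally constant on the whole disc $\DD_{a+1}$. Such a complex has $\HH^*_c=0$ on $\DD^*$, by (C2) and (C3) applied to the chords through $r_{a+1}$. By induction on $l$,
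\[
\HH^*_c(U_I)\cong\HH^*_c(\DD^*,\cE_k),
\]
and $\cE_k$ is locally constant on $\partial\DD_{a+1}$.

Now split $\DD^*$ into the open disc and an open arc $\alpha$. Over the open disc we have $\HH^q_c(\operatorname{int}\DD_{a+1},\cE_k)=\HH^q_c(X\cap\Omega)$, where $\Omega$ is the complement of $V(h_I)$ in an open polydisc of dimension $k-a$. Since $h_e$ divides $h_I$, Proposition~\ref{prop:residual}(b) shows that $X\cap\Omega$ is open and closed in a subset of $\Omega$ defined by $k-e$ equations. By Lemma~\ref{lem:stein}, this group vanishes for $q<(k-a)-(k-e)=e-a$.

On the arc, local constancy gives $\HH^q_c(\alpha,\cE_k)\cong\HH_c^{q-1}(G_k\cap\{t=t_0\})$ for any $t_0\in\alpha$. The same argument, in a polydisc of dimension $k-a-1$, shows that this vanishes for $q-1<e-a-1$. The exact sequence of the decomposition of $\DD^*$ finishes the proof.
\end{proof}

\begin{proposition}\label{prop:lefschetz}
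$\HH_q(X\cap\DD,\ Z^{(i)}\cap\DD)=0$ for $q\le i$.
\end{proposition}

\begin{proof}
For $0\le a\le k-i$, put $M_a=X\cap\DD\cap(L_a\cup\cZ^{(i)})$. These compact sets decrease from $M_0=X\cap\DD$ to $M_{k-i}=Z^{(i)}\cap\DD$; the last equality holds because $L_{k-i}\subset\cZ^{(i)}$. By (C1), it is enough to prove that $\HH^q_c(M_a\setminus M_{a+1})=0$ for $q\le i$ and $a<k-i$.

In \eqref{eq:Z}, the terms of index greater than $a$ lie in $L_{a+1}$. The terms of index at most $a$ lie in $V_{a+i}$. So $\cZ^{(i)}$ and $V_{a+i}$ have the same intersection with $L_a\setminus L_{a+1}$. In the notation of Proposition~\ref{prop:vanish}, this gives
\[
M_a\setminus M_{a+1}=\bigcup_{e>a+i}U_{\{e\}}.
\]
The intersections of these open sets are the $U_I$ with $I\subset\{a+i+1,\dots,k\}$. Such a set $I$ satisfies $\max I\ge a+i+|I|$. Hence, for $q\le i$,
\[
q+|I|-1<\max I-a .
\]
So $\HH_c^{q+|I|-1}(U_I)=0$ by Proposition~\ref{prop:vanish}, and we conclude by (C4).
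\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:basic} and \ref{thm:skeleta}]
The $\cZ^{(i)}$ increase with $i$, because $V_b\subset V_{b+1}$ and $L_{k-i}\subset L_{k-i-1}$. Each term $L_a\cap V_{a+i}$ is defined by $k-i$ equations of degree at most $m\,d^{O(k)}$.

By Proposition~\ref{prop:residual}(a) and Lemma~\ref{lem:dim}, $\Delta_j$ vanishes on $V_{a+i}$ for $j>a+i$. So the projection of $L_a\cap V_{a+i}$ to the coordinates $z_{a+1},\dots,z_{a+i}$ has finite fibres, and $\dim_\C\cZ^{(i)}\le i$. On $B$, each of these $i$ coordinates lies in a set of real dimension one once the preceding coordinates are fixed. So $\dim_\R Y^{(i)}\le i$. Since $V_i\subset\cZ^{(i)}$, Proposition~\ref{prop:residual}(c) gives Theorem~\ref{thm:basic}(a).

The sets $X\cap V_b\cap L_a$ form a family closed under intersection. Proposition~\ref{prop:spine} applies to each of them, and $Z^{(i)}$ is a finite union of them. By the Mayer--Vietoris sequence for closed semi-algebraic sets and the five lemma, both inclusions
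\[
Y^{(i)}=Z^{(i)}\cap B\ \subset\ Z^{(i)}\cap\DD\ \subset\ Z^{(i)}
\]
induce isomorphisms in homology. This includes the case $Z^{(k)}=X$. Together with Proposition~\ref{prop:lefschetz}, it proves Theorem~\ref{thm:basic}(b) and Theorem~\ref{thm:skeleta}.

Finally, $\HH_q(Z^{(i)},Z^{(i-1)})\cong\HH_q(Y^{(i)},Y^{(i-1)})$. Since $\dim_\R Y^{(i)}\le i$, this group is zero for $q>i$ and free for $q=i$. For $q<i$ it lies between two zero groups in the exact sequence
\[
\HH_{q+1}(X,Z^{(i)})\to\HH_q(Z^{(i)},Z^{(i-1)})\to\HH_q(X,Z^{(i-1)}).
\]
This proves Theorem~\ref{thm:basic}(c).
\end{proof}

\subsection{Implementing Step 4: proof of Theorem~\ref{thm:basis}}

This step makes no use of the complex structure.

\begin{proposition}\label{prop:chains}
Let $\emptyset=E_{-1}\subset E_0\subset\cdots\subset E_N\subset\R^N$ be compact semi-algebraic sets of complexity at most $C$, with $\dim E_i\le i$. With complexity $C^{N^{O(1)}}$ one can compute, for every $i$:
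\begin{enumerate}[(a)]
\item a closed set $S_i$ of dimension less than $i$, with $E_{i-1}\subset S_i\subset E_i$, such that $E_i\setminus S_i$ is an oriented $i$-manifold, together with the set $\mathcal S_i$ of its sheets;
\item an integer matrix whose kernel is the subgroup $\HH_i(E_i,E_{i-1})$ of $\HH_i(E_i,S_i)=\Z^{\mathcal S_i}$;
\item an integer matrix inducing the boundary map $\HH_i(E_i,E_{i-1})\to\HH_{i-1}(E_{i-1},E_{i-2})$, when $i\ge1$.
\end{enumerate}
The entries of the matrices are bounded by $C^{N^{O(1)}}$.
\end{proposition}

\begin{proof}
Let $p_i$ be the projection to the first $i$ real coordinates. For a compact semi-algebraic set $A$ of dimension at most $i$, let $\Irr_i(A)$ be the set of points having no open neighbourhood in $A$ on which $p_i$ is an injective open map to $\R^i$. This set is closed, and is defined using a bounded number of quantifier blocks. By cell decomposition, $p_i(\Irr_i(A))$ has dimension less than $i$. Over its complement, $A$ is a finite covering.

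\emph{Sheets.} For $i=N,\dots,1$, compute a non-zero polynomial $Q_i(x_1,\dots,x_i)$ vanishing on $E_{i-1}\cup\Irr_i(E_i)$, and make it $i$-monic by a shear at level $i$. Put $Q_0=1$ and $S_i=E_i\cap\{Q_i=0\}$. Since $Q_l$ vanishes on $E_i$ for $l>i$, the maps $p_i|_{E_i}$ and $p_{i-1}|_{S_i}$ have finite fibres. The set $E_i\setminus S_i$ is a finite covering of $\{Q_i\ne0\}$, and we orient it by $p_i$. This gives (a).

For $i=0$ there is nothing more to do, so let $i\ge1$. As $\HH_i(S_i,E_{i-1})=0$, the group $\HH_i(E_i,E_{i-1})$ consists of those $c\in\Z^{\mathcal S_i}$ whose boundary $\partial c\in\HH_{i-1}(S_i)$ maps to zero in $\HH_{i-1}(S_i,E_{i-1})$.

\emph{Test points.} Compute a non-zero multiple $Q'(x_1,\dots,x_{i-1})$ of $Q_{i-1}$ that vanishes on $\Irr_{i-1}(S_i)$, and is divisible by the discriminant in $x_i$ of the square-free part of $Q_i$. Over $\{Q'\ne0\}$, the set $S_i$ is a finite covering, oriented by $p_{i-1}$, and $E_{i-1}$ is a union of its components. The rest of $S_i$ has dimension less than $i-1$.

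Choose a point in each component of $\{Q'\ne0\}$. Call the points of $S_i$ lying over these \emph{test points}. A class in $\HH_{i-1}(S_i,E_{i-1})$ is zero if and only if its local multiplicities vanish at the test points outside $E_{i-1}$. Every sheet of $E_{i-1}$ contains a test point. So the matrices in (b) and (c) are both made of the multiplicities of $\partial[\sigma]$ at test points $y$, for $\sigma\in\mathcal S_i$.

\emph{Multiplicities.} Near $p_i(y)$, the set $\{Q_i=0\}$ is the graph of a continuous function of $x_1,\dots,x_{i-1}$. Over each of its two sides, $E_i$ is a disjoint union of graphs. Each of these extends continuously to $\{Q_i=0\}$, because its set of limit values at a point is non-empty, connected and finite. Those that pass through $y$ are bounded near $y$ by the unique local branch of $S_i$. Hence the multiplicity of $\partial[\sigma]$ at $y$ is
\[
(-1)^{i-1}(n_--n_+).
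\]
Here $n_\pm$ is the number of half-branches at $y$ of the curve $\sigma\cap p_{i-1}^{-1}(p_{i-1}(y))$ on which $\pm(x_i-y_i)>0$. The components of this curve are graphs over intervals of the $x_i$-axis. So $n_\pm$ is found by computing these components and testing which of them have $y$ in their closure.

Every object above is obtained from the $E_i$, after a linear change of coordinates, by a bounded number of successive operations from Section~\ref{subsec:tools} and one discriminant. This gives the bounds.
\end{proof}

\begin{algorithm}[Homology bases]\label{alg:basis}\leavevmode

\noindent\textbf{Input:} $X$ as in Theorem~\ref{thm:basis}.

\noindent\textbf{Output:} The cycles $\gamma_{i,p}$ and the orders of their classes.

\noindent\textbf{Procedure:}
\begin{enumerate}[1.]
\item Run Algorithm~\ref{alg:skeleta}.
\item Apply Proposition~\ref{prop:chains} to the sets $E_i=Y^{(\min(i,k))}\subset\R^{2k}$. Compute bases of the lattices $C_i=\HH_i(Y^{(i)},Y^{(i-1)})$ and the matrices of $\partial_i:C_i\to C_{i-1}$.
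\item Using the Smith normal form, decompose $\ker\partial_i/\operatorname{im}\partial_{i+1}$ into non-zero cyclic groups. For each, output its order and a generator lifted to $\ker\partial_i$.
\end{enumerate}

\noindent\textbf{Complexity:} $(sd)^{k^{O(1)}}$.
\end{algorithm}

\begin{proof}[Proof of Theorem~\ref{thm:basis}]
By Theorems~\ref{thm:basic} and~\ref{thm:skeleta}, $\HH_q(Y^{(i)},Y^{(i-1)})=0$ for $q\ne i$, and $Y^{(k)}\hookrightarrow X$ induces an isomorphism in homology. As for cellular homology, the exact sequences of these pairs identify $\ker\partial_i$ with $\HH_i(Y^{(i)})$. They also show that $\HH_i(Y^{(i)})\to\HH_i(X)$ is surjective with kernel $\operatorname{im}\partial_{i+1}$. So the output consists of semi-algebraic cycles with the required property.

The matrices of Proposition~\ref{prop:chains} have size and entries bounded by $(sd)^{k^{O(1)}}$. Integer kernels and Smith normal forms, with their transformation matrices, are computable in polynomial time \cite{KB}. The bounds follow.
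\end{proof}

\section{Conclusion and open problems}\label{sec:conclusion}

We have shown that cellular filtrations, semi-algebraic skeleta and homology bases of an arbitrary complex affine variety can all be computed with singly exponential complexity, uniformly in the degree.

Our method does not give the same bounds for all closed semi-algebraic sets, which is the general form of the problem in \cite{BP}. The complex structure is used in two places. In Proposition~\ref{prop:spine}, a disc shrinks to a tree through finitely many given points, whereas an interval cannot shrink to a finite set. In Proposition~\ref{prop:lefschetz}, we use that an intersection of Stein sets is Stein, whereas an intersection of real cells need not be a cell.

Two questions remain for varieties themselves. The first is whether the complexity in Theorem~\ref{thm:basis} can be lowered to $(sd)^{O(k)}$. The second is whether the degree bound of Theorem~\ref{thm:basic} holds for \'etale cohomology in positive characteristic, where the use of Sard's theorem in Algorithm~\ref{alg:tower} breaks down.

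\begin{thebibliography}{99}

\bibitem{AF} A.~Andreotti and T.~Frankel, \emph{The Lefschetz theorem on hyperplane sections}, Ann. of Math. \textbf{69} (1959).

\bibitem{Basu} S.~Basu, \emph{Computing the first few Betti numbers of semi-algebraic sets in single exponential time}, J. Symbolic Comput. \textbf{41} (2006).

\bibitem{BK1} S.~Basu and N.~Karisani, \emph{Efficient simplicial replacement of semi-algebraic sets}, arXiv:2009.13365.

\bibitem{BK2} S.~Basu and N.~Karisani, \emph{Computing the homology functor on semi-algebraic maps and diagrams}, arXiv:2207.10497.

\bibitem{BP} S.~Basu and S.~Percival, \emph{Efficient computation of a semi-algebraic basis of the first homology group of a semi-algebraic set}, arXiv:2107.08947.

\bibitem{BPR} S.~Basu, R.~Pollack and M.-F.~Roy, \emph{Algorithms in real algebraic geometry}, 2nd ed., Springer, 2006.

\bibitem{Bei} A.~Beilinson, \emph{On the derived category of perverse sheaves}, in: $K$-theory, arithmetic and geometry, Lecture Notes in Math. 1289, Springer, 1987.

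\bibitem{BCL} P.~B\"urgisser, F.~Cucker and P.~Lairez, \emph{Computing the homology of basic semialgebraic sets in weak exponential time}, J. ACM \textbf{66} (2018), arXiv:1706.07473.

\bibitem{Hamm} H.~Hamm, \emph{Zum Homotopietyp Steinscher R\"aume}, J. Reine Angew. Math. \textbf{338} (1983).

\bibitem{Heintz} J.~Heintz, \emph{Definability and fast quantifier elimination in algebraically closed fields}, Theoret. Comput. Sci. \textbf{24} (1983).

\bibitem{HMS} A.~Huber and S.~M\"uller-Stach, \emph{Periods and Nori motives}, Springer, 2017.

\bibitem{Jou} J.-P.~Jouanolou, \emph{Une suite exacte de Mayer--Vietoris en $K$-th\'eorie alg\'ebrique}, in: Algebraic $K$-theory I, Lecture Notes in Math. 341, Springer, 1973.

\bibitem{KB} R.~Kannan and A.~Bachem, \emph{Polynomial algorithms for computing the Smith and Hermite normal forms of an integer matrix}, SIAM J. Comput. \textbf{8} (1979).

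\bibitem{Kar} K.~Karchyauskas, \emph{A generalized Lefschetz theorem}, Funct. Anal. Appl. \textbf{11} (1977).

\bibitem{KS} M.~Kashiwara and P.~Schapira, \emph{Sheaves on manifolds}, Springer, 1990.

\bibitem{Kollar} J.~Koll\'ar, \emph{Sharp effective Nullstellensatz}, J. Amer. Math. Soc. \textbf{1} (1988).

\bibitem{LPV} P.~Lairez, E.~Pichon-Pharabod and P.~Vanhove, \emph{Effective homology and periods of complex projective hypersurfaces}, arXiv:2306.05263.

\bibitem{LM} L\^e D\~ung Tr\'ang and A.~Menegon Neto, \emph{Vanishing polyhedron and collapsing map}, Math. Z. \textbf{286} (2017).

\bibitem{LT} L\^e D\~ung Tr\'ang and B.~Teissier, \emph{Vari\'et\'es polaires locales et classes de Chern des vari\'et\'es singuli\`eres}, Ann. of Math. \textbf{114} (1981).

\bibitem{Nori} M.~Nori, \emph{Constructible sheaves}, in: Algebra, arithmetic and geometry (Mumbai, 2000), Tata Inst. Fund. Res., 2002.

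\bibitem{Sch1} P.~Scheiblechner, \emph{Castelnuovo--Mumford regularity and computing the de Rham cohomology of smooth projective varieties}, Found. Comput. Math. \textbf{12} (2012).

\bibitem{Sch2} P.~Scheiblechner, \emph{Effective de Rham cohomology -- the general case}, arXiv:1203.5706.

\bibitem{Sol} P.~Solern\'o, \emph{Effective {\L}ojasiewicz inequalities in semialgebraic geometry}, Appl. Algebra Engrg. Comm. Comput. \textbf{2} (1991).

\bibitem{Vogel} W.~Vogel, \emph{Lectures on results on B\'ezout's theorem}, Tata Institute and Springer, 1984.

\end{thebibliography}

\end{document}
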